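# Binary codes and sphere packings fall exponentially short of their linear programming bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every relative distance $0<\delta<1/2$, we prove that the optimal rate of binary codes is strictly smaller than the rate of Delsarte's linear program. We also prove that the sphere packing density in $\mathbb R^n$ is exponentially smaller than the Cohn–Elkies bound. These programs gave the best known asymptotic upper bounds for the two problems. In both proofs, attaining the bound forces the distance distribution to oscillate at frequencies that additive combinatorics rules out.

## 1. Introduction

Logarithms are natural, and $H$ is the binary entropy function. Let $A(n,d)$ be the largest size of a binary code of length $n$ and minimum distance $d$. Put
$$R(\delta)=\limsup_{n\to\infty} \tfrac1n\log A(n,\lceil\delta n\rceil).$$
Define $R_{LP}(\delta)$ in the same way from the optimum of Delsarte's program [D]. Let $\Delta_n$ be the sphere packing density of $\mathbb R^n$.

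**Previous results.** From 1977 to 2026 the best upper bounds on $R(\delta)$ were those of McEliece, Rodemich, Rumsey and Welch [MRRW]. Friedman and Tillich [FT] proposed improving them through an isoperimetric problem on the cube. Samorodnitsky [Sam] showed, by a modified logarithmic Sobolev inequality, that this route gives no improvement.

In 2026 the bounds were improved by OpenAI [O, Ch. 2], by Alrabiah and Guruswami [AG], and by Gay, Jeronimo and Liu [GJL]. Salmon [S1, S2] then determined $R_{LP}$ exactly, and $R\le R_{LP}$ is the best bound known. At $\delta=\frac12-\frac1\pi$, for example, [MRRW] gives $0.50178$ bits, while $R_{LP}$ is exactly $\frac12$ bit.

For packings, the Kabatiansky–Levenshtein bound [KL] was superseded in [O, Ch. 1]. There the Cohn–Elkies program [CE] was shown to have value $(e/2\pi)^{n/2+o(n)}=2^{-(0.6044\ldots+o(1))n}$, as conjectured in [ACHLT].

Both programs are therefore exhausted at the exponential scale. We go past both.

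**Theorem A.** For every $\delta\in(0,\frac12)$, we have $R(\delta)<R_{LP}(\delta)$.

**Theorem B.** $\displaystyle\limsup_{n\to\infty}\Delta_n^{1/n}<\sqrt{e/2\pi}$.

The codes need not be linear, and the packings need not be lattices. The gaps in the exponents are positive constants. We do not estimate them, and the values our proofs would give are very small.

**Method.** The main new ingredients are two *non-resonance* estimates, Propositions 8 and 10. They say that the distance distribution of a near-extremal code or packing has exponentially small correlation with certain frequencies. A test function may then violate the usual sign conditions, provided the violation oscillates at those frequencies. This freedom gives an exponential gain.

Along the way we rederive the bounds of [S2] and [O] in a form that can be perturbed.

**Tools.** Besides standard analysis, we use two results.

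* **(PFR)** For each prime $p$ there is $C_p$ with the following property. If $K\ge2$ and $A\subset\mathbb F_p^n$ has at least $|A|^3/K$ additive quadruples, then some coset of a subspace of size at most $|A|$ contains at least $K^{-C_p}|A|$ points of $A$. This is the Balog–Szemerédi–Gowers theorem [TV, §2.5] combined with the polynomial Freiman–Ruzsa theorem [GGMT, Theorem 1.1].
* **(BE)** A conjugation-invariant probability measure on $\mathbb C$ whose logarithmic potential satisfies $u(z)\le u(|z|)$ is a weak limit of normalized zero-counting measures of polynomials with positive coefficients [BE, Theorem 1].

Throughout, $n\to\infty$, possibly along a subsequence, after all other constants are fixed. A quantity is *negligible* if it is $O(e^{-\eta n})$ for some fixed $\eta>0$.

## 2. Polynomials and potentials

For a code $C\subset\{0,1\}^n$, put
$$\rho=\frac{|C|}{2^n},\qquad a_w=\frac{\#\{(x,y)\in C^2:d(x,y)=w\}}{|C|\binom nw}.$$
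For $P=\sum P_wz^w$ of degree at most $n$, put
$$L(P)=\sum_w a_wP_w,\qquad P^*(\zeta)=(1+\zeta)^nP\Big(\frac{1-\zeta}{1+\zeta}\Big).$$
Delsarte's inequalities say that
$$L(P)=\sum_k b_kP^*_k,\qquad b_k\ge0,\quad b_0=\rho. \tag{1}$$
Delsarte's bound is the infimum of $2^nP(0)/P(1)$ over all $P$ with $P(1)>0$, all $P_k^*\ge0$, and $P_w\le0$ for $w\ge d$.

A *potential* is a continuous subharmonic function $U$ on $\mathbb C$ such that $U(\bar z)=U(z)$ and $U(z)-\log|z|$ has a finite limit at infinity. Its dual is the potential
$$U^*(\zeta)=\log|1+\zeta|+U\Big(\frac{1-\zeta}{1+\zeta}\Big).$$
Thus $|P|\le e^{nU}$ if and only if $|P^*|\le e^{nU^*}$.

Call $U$ *positive* if $U(z)\le U(|z|)$. Call it *symmetric* if $U(-z)=U(z)$ and $U(1/z)=U(z)-\log|z|$. Duality preserves symmetry, and it exchanges the unit circle $\mathbb T$ with the imaginary axis.

**Lemma 1.**

(a) If $U$ is positive and $0<\varepsilon<1$, then $T_\varepsilon U(z)=\log|1+\varepsilon z|+U\big(\frac{z+\varepsilon}{1+\varepsilon z}\big)$ is positive. Consequently, if $U^*$ is positive, so is the dual of $U(e^{-\ell}z)$ for every $\ell>0$.

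(b) Let $U$ be symmetric and harmonic off $\mathbb T\cup i\mathbb R$. If $U(e^{i\theta})$ is nonincreasing on $[0,\pi/2]$, then $U$ is positive.

*Proof.* (a) The function $\tilde U(x,y)=\log|x|+U(y/x)$ is subharmonic in each variable and is at most $\tilde U(|x|,|y|)$. By the maximum principle it is nondecreasing in each variable on the positive quadrant. Now use $T_\varepsilon U(z)=\tilde U(1+\varepsilon z,z+\varepsilon)$. The dual of $U(e^{-\ell}z)$ is $T_{\tanh(\ell/2)}U^*$ plus a constant.

(b) Write $U(z)=V(z^2)$. In the unit disc, $V$ is subharmonic, and it is harmonic off $[-1,0]$. For $0<\alpha<\pi$, let $V'$ be $V$ composed with reflection in the line $e^{i\alpha}\mathbb R$. On the half-disc $\alpha-\pi<\arg z<\alpha$, the function $V'-V$ is subharmonic with boundary values at most $0$. Hence $V(re^{2i\alpha})\le V(r)$ for $r\le1$. Symmetry covers $|z|>1$. ∎

For positive $U$, put $I_U(x)=\sup_{r>0}(x\log r-U(r))$. This function is continuous on $[0,1]$, and $I_U(0)=-U(0)$. By Cauchy's estimate,
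$$|P|\le e^{nU}\quad\Longrightarrow\quad |P_w|\le e^{-nI_U(w/n)}.\tag2$$

**Lemma 2.** If $U$ is positive, there are polynomials $P$ of degree $n$ with $|P|\le e^{nU}$ and $P_w\ge e^{-nI_U(w/n)-o(n)}$, uniformly for $0\le w\le n$.

*Proof.* Apply (BE) to the Riesz measure of $U$. It has mass one, so the zero-counting measures converge on the Riemann sphere. After scaling, we obtain polynomials $Q_j$ with positive coefficients such that $u_j=\log|Q_j|/\deg Q_j\to U$ in $L^1_{\rm loc}$. Hartogs' lemma gives $\sup_{\mathbb C}(u_j-U)\le o(1)$. Since $u_j(r)=\max_{|z|\le r}u_j(z)$, convergence is uniform on compact subsets of $(0,\infty)$.

The function $T_\varepsilon u_j$ also comes from a polynomial with positive coefficients. It converges to $T_\varepsilon U$ uniformly on $[0,\infty)$, and $T_\varepsilon U\to U$ uniformly as $\varepsilon\to0$. So for each $\xi>0$ there is $Q$, of some degree $N$ and with positive coefficients, such that $|Q|\le e^{NU}$ on $\mathbb C$ and $Q\ge e^{N(U-\xi)}$ on $[0,\infty)$.

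By the method of types, uniformly for $0\le w\le mN$,
$$\log (Q^m)_w=\inf_{r>0}\big(m\log Q(r)-w\log r\big)-o(m).$$
Take a constant multiple of $Q^m(1+z)^{n-mN}$ with $m=\lfloor n/N\rfloor$, and let $\xi\to0$ slowly. ∎

## 3. The extremal potential

The following function solves the obstacle problem of [S2]. We give a direct construction that yields the extra properties we need.

**Proposition 3.** For each $\delta\in(0,\frac12)$ there is a symmetric potential $\Phi$, harmonic off $\mathbb T\cup i\mathbb R$, with $\Phi(1)=0$ and $\Phi(0)=-c$. The number $c=c(\delta)$ is continuous in $\delta$, and the following hold.

(a) $\Phi(z)<\Phi(|z|)$ off $\mathbb R\cup\mathbb T$, and $\Phi^*(e^{i\theta})$ is nonincreasing on $[0,\pi/2]$. Hence $\Phi$ and $\Phi^*$ are positive.

(b) At each point $z$ in the support of $\Delta\Phi$, either $|z|=1$ and $\Phi(z)=0$, or $\zeta=\frac{1-z}{1+z}$ satisfies $|\zeta|=1$ and $\Phi^*(\zeta)=\log2-c$.

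(c) For $\sigma\ge0$, the function $\Phi(e^{-\sigma})$ is convex. Near $0$ it equals $-\delta\sigma+c_3\sigma^3+O(\sigma^5)$, with $c_3>0$.

(d) There are $\beta_1,q_3\in(0,\frac12)$ with $H(\beta_1)>c$ and $\delta<q_1:=2\beta_1(1-\beta_1)<q_3$, and an open interval $\mathcal I\subset(0,\pi/2)$, with the following property. Uniformly for $\theta\in\mathcal I$, we have $\Phi(re^{i\theta})\le q_3\log r$ for $r\le1$ near $1$, and the arclength density of $\Delta\Phi$ at $e^{i\theta}$ is bounded away from zero.

*Proof.* Let $g(t)=\frac12\big(1-\sqrt{t/(t-1)}\big)$ for $t\le0$, and $g(t)=\frac12$ for $t\ge0$. This function is nondecreasing. For $\tau<1$ and $t\notin(-\infty,\tau]$, put
$$\omega(t)=\frac1\pi\int_{\mathbb R}\frac{\xi\,G(v)}{\xi^2+v^2}\,dv,\qquad \xi=\sqrt{t-\tau},\quad G(v)=g(\tau-v^2).$$
This is the Schwarz integral of $G$ in the half-plane $\operatorname{Re}\xi>0$. It has three properties.

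* $G$ is Hölder continuous, and it is analytic and zero at infinity. So $\omega$ extends continuously to each side of the slit, $\operatorname{Re}\omega=g$ there, and $\omega=O(|t|^{-1/2})$.
* For real $t>\tau$, we have $\omega(t)=\mathbb E\,g(\tau-(t-\tau)V^2)$ with $V$ standard Cauchy. So $\omega$ is strictly decreasing there, and $0<\omega(t)<g(\tau)$.
* Integration by parts gives $\omega=g(\tau)+\frac2\pi\int_0^\infty\arctan(\xi/v)\,dG(v)$. So $\operatorname{Im}\omega<0$ in the upper half-plane, and hence $\omega'(1)<0$.

As $\tau$ runs through $(-\infty,1)$, the value $\omega(1)$ increases continuously and strictly from $0$ to $\frac12$. Choose $\tau$ with $\omega(1)=\delta$. For $s=\sigma+i\theta$ with $\sigma\ge0$ and $|\theta|\le\pi/2$, define
$$\Phi(e^{-s})=-\operatorname{Re}\int_0^s\omega(\cosh^2u)\,du,\qquad c=\int_0^\infty\omega(\cosh^2\sigma)\,d\sigma .$$
Extend $\Phi$ by symmetry. Continuity of $c$ and property (c) follow from these formulas. With $t=\cosh^2s$, we have
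$$\partial_\sigma\Phi=-\operatorname{Re}\omega(t),\qquad\partial_\theta\Phi=\operatorname{Im}\omega(t).$$

The jump of the normal derivative is $1-2\operatorname{Re}\omega\ge0$ across $\sigma=0$, and $-2\operatorname{Im}\omega\ge0$ across $\theta=\pi/2$. The finitely many corner points are removable. Thus $\Phi$ is a potential. It strictly decreases in $\theta\in(0,\pi/2)$ when $\sigma>0$, which gives the first half of (a).

On $\mathbb T$ we have $t=\cos^2\theta$. Here $\Phi=0$ when $t\ge\tau$, and the jump vanishes when $t<\tau$.

On $\theta=\pi/2$ we have $t=-\sinh^2\sigma$ and $g(t)=\frac12(1-\tanh\sigma)$. The corresponding value of $\Phi^*$ is $\log2+\Phi-\frac12\log(1+e^{-2\sigma})$. Its $\sigma$-derivative is $g(t)-\operatorname{Re}\omega(t)$. For $t\le\tau$ this derivative vanishes, so the value is $\log2-c$. For $t>\tau$ it is positive, and the jump vanishes. This proves (a) and (b).

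For (d), put $t_*=\max(\tau,0)$ and write $\omega(t_*)=2\beta(1-\beta)$ with $\beta\le\frac12$. Note that $\omega(t_*)>\delta$. It suffices to prove $c<H(\beta)$. We can then take $\beta_1$ slightly below $\beta$, and let $\mathcal I$ be a short interval on which $\cos^2\theta$ is slightly above $t_*$.

If $\tau\ge0$, then $\beta=\frac12$. The function $\Phi^*$ is nondecreasing on $[0,1]$, with right derivative $1-2\delta>0$ at $0$. So $\log2-c=\Phi^*(1)>\Phi^*(0)=0$.

If $\tau<0$, consider $f=\omega+2t\omega^2$. It is bounded and holomorphic in the upper half-plane, and real on $[\tau,\infty)$. At $t=-\sinh^2\sigma<\tau$,
$$\operatorname{Im}f=(1+4tg(t))\operatorname{Im}\omega=\big(1-(1-e^{-2\sigma})\tanh\sigma\big)\operatorname{Im}\omega\le0 .$$
Hence $\operatorname{Im}f\le0$ in the upper half-plane, and $f$ is nonincreasing on $(\tau,\infty)$. For $t=\cosh^2\sigma$ and $j=\omega(t)/2$, the inequalities $f(t)\le f(0)$ and $4t>e^{2\sigma}-1$ give $e^{2\sigma}j^2<(\beta-j)(1-\beta-j)$. Computing the area $c$ by horizontal slices,
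$$c<\int_0^{\beta(1-\beta)}\log\frac{(\beta-j)(1-\beta-j)}{j^2}\,dj=H(\beta).\qquad∎$$

Write $I=I_\Phi$. Then $I(0)=c$, and $I=0$ on $[\delta,1-\delta]$. The next statement and its proof are due to Salmon [S2].

**Proposition 4.** $R_{LP}(\delta)\ge\log2-c(\delta)$.

*Proof.* Use $\Phi$ and $c$ for some $\delta'>\delta$. Suppose that $P$ is feasible at distance $\delta n$ and $P(0)/P(1)\le e^{-cn}$. Normalize so that $\sum|P_w|=1$. On $\mathbb T$ we have $|P|\le1$ and $|P^*|\le P^*(1)\le2^ne^{-cn}$. By (b) and the maximum principle, $|P|\le e^{n\Phi}$ everywhere. By (2) and (c), the sum $\sum_{w<\delta n}|P_w|$ is negligible. Then $P(1)=-1+o(1)$, a contradiction. Let $\delta'\downarrow\delta$. ∎

**Proposition 5.** Codes of minimum distance at least $\delta n$ satisfy $\rho\le e^{-cn+o(n)}$. They also satisfy $a_w\le e^{n(I(w/n)-c)+o(n)}$, uniformly in $w$.

*Proof.* Let $N=\max_wa_we^{-nI(w/n)}$. Lemma 2 gives $P$ with $|P|\le e^{n\Phi}$ and $L(P)\ge Ne^{-o(n)}$.

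Fix $\ell>0$. Put $\lambda=-\Phi(e^{-\ell})<\delta\ell$ and $U(z)=\Phi(e^{-\ell}z)+\lambda$. By convexity, $U\ge\Phi$ on $[-1,1]$, so $U^*\ge\Phi^*$ on $[0,\infty)$. Lemma 1(a) shows that $U^*$ is positive. Let $Q^*$ be the polynomial given by Lemma 2 for $U^*$.

By (2), $Q_k^*\ge e^{-o(n)}|P_k^*|$ for all $k$. Also $Q^*_0\ge e^{-o(n)}$. So (1) gives
$$L(Q)\ge e^{-o(n)}\max(N,\rho).$$
On the other hand, $|Q_w|\le e^{\lambda n-\ell w-nI(w/n)}$. Since $a_w=0$ for $0<w<\delta n$,
$$L(Q)\le e^{(\lambda-c)n}+nNe^{(\lambda-\delta\ell)n}.$$
Thus $\max(N,\rho)\le e^{(\lambda-c)n+o(n)}$. Let $\ell\to0$. ∎

## 4. Non-resonance for binary codes

Write $e_p(x)=e^{2\pi ix/p}$. We begin with a weighted form of the approximate duality of Ben-Sasson and Ron-Zewi [BR]. The proof follows the scheme of [BLR].

**Lemma 6.** For each prime $p$ and $\gamma>0$ there is $\eta>0$ such that the following holds for large $n$. If probability measures $\mu,\nu$ on $\mathbb F_p^n$ satisfy $|\sum\mu(x)\nu(y)e_p(x\cdot y)|\ge e^{-\eta n}$, then
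$$\mu(x_0+V)\,\nu(y_0+V^\perp)\ge e^{-\gamma n}$$
for some subspace $V$ and some $x_0,y_0$.

*Proof.* Put $\hat\nu(x)=\sum_y\nu(y)e_p(x\cdot y)$. Let $\epsilon_0=e^{-\eta n}/2$, $\epsilon_{j+1}=\epsilon_j^2/2$ and $S_j=\{|\hat\nu|\ge\epsilon_j\}$. Then $\mu(S_0)\ge\epsilon_0$. For nonempty $A\subset S_j$, Cauchy–Schwarz gives $\mathbb E_{x,x'\in A}|\hat\nu(x-x')|\ge\epsilon_j^2$. So $x-x'\in S_{j+1}$ with probability at least $\epsilon_{j+1}$.

Let $u_A$ be the uniform measure on $A$. By sorting its values, one sees that any measure of mass $m$ dominates $m\,u_A/(1+n\log p)$ for some $A$. Fix $J$ and put $\kappa=\epsilon_J/(1+n\log p)$. Inductively we find sets $A_j\subset S_j$ with
$$\mu\ge\kappa u_{A_0},\qquad u_{A_j}*u_{-A_j}\ge\kappa u_{A_{j+1}}\quad(j<J).$$
For some $j<J$ we have $|A_{j+1}|\le p^{n/J}|A_j|$. Then $A_j$ has at least $|A_j|^3/K$ additive quadruples, where $K=p^{n/J}\kappa^{-2}$. By (PFR), $u_{A_j}(x_1+V)\ge K^{-C_p}$ for some $x_1$ and some subspace with $|V|\le|A_j|$.

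Convolution cannot increase the largest mass of a coset of $V$. Going back along the chain, we find $\mu(x_0+V)\ge\kappa^JK^{-C_p}$ for some $x_0$. Also,
$$\kappa^2K^{-C_p}\le\mathbb E_{v\in V}|\hat\nu(x_1+v)|^2\le\Pr_{y,y'\sim\nu}[y-y'\in V^\perp]\le\max_{y_0}\nu(y_0+V^\perp).$$
Choose $J$ large, and then $\eta$ small. ∎

The point of exact orthogonality modulo $p$ is that it converts correlation at frequency $2\pi j/p$ into correlation at the small frequency $2\pi/p$. At a small frequency a spectral bound is available.

Fix $\beta_1\in(0,\frac12)$. For $\beta\in[\beta_1,\frac12]$, put $v=\beta(1-\beta)$, $\alpha=2\pi/p$ and $m_0=1-\alpha^2v^2/4$. On the cube define
$$M(x,y)=\prod_i\big(m_0+2\alpha(x_i-\beta)(y_i-\beta)\big),\qquad\|f\|_M^2=\sum_{x,y}f(x)f(y)M(x,y).$$
For large $p$, each factor lies in $(0,1+2\alpha]$.

**Lemma 7.** Let $p$ be a sufficiently large prime, and let $\gamma>0$. There is $\eta>0$ such that, for large $n$, all $\beta\in[\beta_1,\frac12]$, all $j\not\equiv0 \pmod p$ and all $f,g\ge0$ on the cube,
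$$\Big|\sum_{x,y}f(x)g(y)e_p(j\,d(x,y))\Big|\le e^{-\eta n}\|f\|_1\|g\|_1+e^{\gamma n}\|f\|_M\|g\|_M .$$

*Proof.* In one coordinate, put $X=x-\beta$ and $Y=y-\beta$. Orthogonal expansion for the Bernoulli$(\beta)$ measure gives
$$e^{i\alpha XY}=\big(1-\tfrac12\alpha^2v^2+O(\alpha^3)\big)+O(\alpha^2)(X+Y)+\big(i\alpha+O(\alpha^2)\big)XY .$$
Thus $e^{i\alpha XY}=\psi(x)^{\mathsf T}T\psi(y)$, where $\psi(x)=(\sqrt{m_0},\sqrt{2\alpha}\,X)$ and
$$|T_{00}|\le1-\alpha^2v^2/5,\qquad|T_{01}|=|T_{10}|=O(\alpha^{3/2}),\qquad|T_{11}|\le2/3 .$$
For small $\alpha$ we have $(1-|T_{00}|)(1-|T_{11}|)\ge|T_{01}|^2$, so $\|T\|\le1$. Take tensor powers and absorb the phases that depend on one variable only. Since $M>0$, we obtain, for all complex $f',g'$ with $|f'|\le f$ and $|g'|\le g$,
$$\Big|\sum f'(x)g'(y)e_p(x\cdot y)\Big|\le\|f\|_M\|g\|_M .$$
View the cube inside $\mathbb F_p^n$. On $(x_0+V)\times(y_0+V^\perp)$, the phase $e_p(x\cdot y)$ is a function of $x$ times a function of $y$. So the masses of these cosets satisfy
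$$f(x_0+V)\,g(y_0+V^\perp)\le\|f\|_M\|g\|_M.\tag3$$
Finally, $2d(x,y)=n-(\mathbf 1-2x)\cdot(\mathbf 1-2y)$. Apply Lemma 6 to the images of $f/\|f\|_1$ and $g/\|g\|_1$ under $x\mapsto-\frac j2(\mathbf 1-2x)$ and $y\mapsto\mathbf 1-2y$. These maps permute the cosets of every subspace, so (3) finishes the proof. ∎

Let $B_q(w)=\binom nwq^w(1-q)^{n-w}$ and $W=\mathbb Z\cap[\delta n,(1-\delta)n]$. Take $\beta_1$ and $q_1$ from Proposition 3.

**Proposition 8.** Suppose that codes of minimum distance at least $\delta n$ satisfy $\rho=e^{-cn+o(n)}$, and $a_w\le\rho e^{o(n)}$ uniformly on $W$. Let $\theta_1=2\pi j/p$, where $p$ is a sufficiently large prime and $p\nmid j$. Then there is $\eta>0$ such that, for large $n$,
$$\Big|\sum_{w\in W}a_wB_q(w)z^w\Big|\le\rho e^{-\eta n}$$
for all $q\in[q_1,1-q_1]$ and all $z=\pm e^{\pm i\theta_1+s}$ with $s\in\mathbb C$, $|s|\le\eta$.

*Proof.* Call a quantity *small* if its ratio to $\rho$ is negligible. If $q\le\frac12$ and $w>n/2$, then $q^w(1-q)^{n-w}\le2^{-n}$. Hence
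$$\sum_{w>0}a_wB_q(w)\le\rho e^{o(n)}\qquad(0\le q\le\tfrac12).\tag4$$

*Step 1: a truncated kernel.* Fix $\beta_0<\beta_1$ with $H(\beta_0)>c$. Take $p$ so large that Lemma 7 applies and $\log(1+2\alpha)<H(\beta_0)-c$. Let $q=2\beta(1-\beta)$ with $\beta\in[\beta_1,\frac12]$. All estimates below are uniform in $\beta$. With addition modulo $2$, define
$$\varphi(x)=\beta^{|x|}(1-\beta)^{n-|x|}\,1_{|x|\ge\beta_0n},\qquad k=\varphi*\varphi,\qquad\kappa(w)=\sum_{|x|=w}k(x).$$
Then $0\le\kappa\le B_q$, and $\sum_w(B_q-\kappa)(w)$ is negligible. Also $\kappa(0)\le\max\varphi\le e^{-nH(\beta_0)}$, which is small.

*Step 2: localization.* Let $C'$ be $C$ or $C+\mathbf 1$, and correspondingly let $a'_w$ be $a_w$ or $a_{n-w}$. For $0\le f\le1_C$, put $f_u(x)=f(u+x)\varphi(x)$, as in the Elias–Bassalygo argument. Summing over $u$ gives
$$\frac1{|C|}\sum_u\|f_u\|_1^2\le\sum_wa_w\kappa(w)\le\rho e^{o(n)}.$$
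Next separate the diagonal terms, and drop the truncation in the others. For some $\gamma>0$ this gives
$$\frac1{|C|}\sum_u\|f_u\|_M^2\le(1+2\alpha)^n\kappa(0)+m_0^n\sum_{w>0}a_wB_{q'}(w)\le\rho e^{-2\gamma n},$$
where $q'=q(1-2\alpha v/m_0)\le\frac12$. The same bounds hold for $0\le g\le1_{C'}$.

Apply Lemma 7 with this $\gamma$ to $f_u$ and $g_u$, sum over $u$, and use Cauchy–Schwarz. It follows that
$$\frac1{|C|}\sum_{x,y}f(x)g(y)k(x+y)e^{\pm i\theta_1d(x,y)}$$
is small. By splitting into positive and negative parts, the same holds uniformly for $f=\chi_S1_C$ and $g=\chi_S1_{C'}$, where $\chi_S$ is a Walsh character. Now $(\pm e^s)^{d(x,y)}=\sum_Sc_S\chi_S(x)\chi_S(y)$, with
$$\sum_S|c_S|=2^{-n}\big(|1+e^s|+|1-e^s|\big)^n\le e^{|s|n}.$$
Therefore
$$e^{-|s|n}\sum_{w=0}^na'_w\kappa(w)z^w\quad\text{is small.}\tag5$$

*Step 3: the terms outside $W$.* For $0<r<1$, the kernel $k(x+y)r^{d(x,y)}$ is positive semidefinite. Cauchy–Schwarz for $1_C$ and $1_{C+\mathbf 1}$, followed by (4), gives
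$$\sum_{w<\delta n}a_{n-w}\kappa(w)\le r^{-\delta n}\sum_wa_w\kappa(w)r^w\le r^{-\delta n}\big(\kappa(0)+(1-q+qr)^n\rho e^{o(n)}\big).$$
Since $q\ge q_1>\delta$, this is small for a fixed $r$ near $1$.

The same argument applies with $B_{1/2}$ in place of $\kappa$. As $\kappa(w)\le B_{1/2}(w)$ for $w>n/2$, the sum $\sum_{w>(1-\delta)n}a_w\kappa(w)$ is small too. So are $\kappa(0)$ and $\kappa(n)\le2^{-n}$.

We may therefore restrict (5) to $W$, and then replace $\kappa$ by $B_q$. For $|s|$ small enough, the case $C'=C$ proves the proposition for $q\le\frac12$. The case $C'=C+\mathbf 1$, after the substitution $w\mapsto n-w$, proves it for $q\ge\frac12$. ∎

## 5. Proof of Theorem A

Suppose the theorem fails at $\delta$. By Propositions 4 and 5, there are codes of minimum distance at least $\delta n$ with
$$\rho=e^{-cn+o(n)},\qquad a_w\le\rho e^{nI(w/n)+o(n)}.\tag6$$
Choose $\theta_1=2\pi j/p\in\mathcal I$ and $\eta$ as in Proposition 8. Fix $q_2\in(q_1,q_3)$, and put
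$$\Xi(w)=(n+1)\int_{q_1}^{1-q_1}B_q(w)\,dq\in[0,1].$$
After decreasing $\eta$, we have $1-\Xi(w)\le e^{-\eta n}$ for $q_2n\le w\le(1-q_2)n$.

Let $\mathcal D=\{\pm e^{\sigma\pm i\theta}:|\sigma|\le h,\ |\theta-\theta_1|\le h\}$ and $J=\mathcal D\cap\mathbb T$. Choose $h<\eta/2$ so small that Proposition 3(d) applies on $\mathcal D$. By symmetry,
$$\Phi(z)\le\max\big(q_3\log|z|,(1-q_3)\log|z|\big)\qquad(z\in\mathcal D).$$

**The perturbation.** Put $y(z)=-4z^2/(1-z^2)^2$. This function is real on $\mathbb R\cup i\mathbb R\cup\mathbb T$, and $y(e^{i\theta})=1/\sin^2\theta$. Choose a smooth $\chi\ge0$, supported in the interior of $y(J)\subset(1,\infty)$, with $\int\chi(v)v^{-2}dv=1$. Define
$$\Pi(z)=\int\chi''(v)\log|y(z)-v|\,dv .$$
The function $\Pi$ is continuous on the Riemann sphere, and $\Delta\Pi$ is a signed measure of bounded density on $J$. Off the interior of the arcs $J$,
$$\Pi(z)=-\operatorname{Re}\int\frac{\chi(v)}{(v-y(z))^2}\,dv .$$
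So $\Pi(0)=-1$, and $\Pi(z)=O(|z-1|^4)$ near $1$. Moreover $\Pi\le0$ on $\mathbb R\cup\{\infty\}\cup(\mathbb T\setminus J)$, and $\Pi<0$ at the endpoints of $J$.

For small $\epsilon>0$, Proposition 3(d) shows that $\Psi=\Phi+\epsilon\Pi$ is a symmetric potential. The dual point $\zeta=e^{i\theta}$ has $y=\sin^2\theta$, so there $\Pi$ decreases in $\theta\in[0,\pi/2]$. By Lemma 1(b), $\Psi^*$ is positive.

For small $\epsilon$ we also have
$$\Psi(z)\le\max\big(q_2\log|z|,(1-q_2)\log|z|\big)\qquad(z\in\partial\mathcal D),\tag7$$
$$\Psi(z)\le\Phi(|z|)+(1-2\delta)\epsilon\qquad(|z|\ge1,\ z\notin\operatorname{int}\mathcal D),\tag8$$
$$\Psi(e^{-\epsilon})>-\delta\epsilon.\tag9$$
For (7), use $\Pi<0$ near the endpoints of $J$, and $q_2<q_3$ elsewhere. For (8), adjoin $\infty$ to make the region compact. There $\Phi(z)-\Phi(|z|)\le0$, with equality only at points where $\Pi\le0$. So this difference is bounded away from zero where $\Pi\ge1-2\delta$. For (9), Proposition 3(c) gives $\Psi(e^{-\epsilon})=-\delta\epsilon+c_3\epsilon^3+O(\epsilon^5)$.

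Fix such an $\epsilon$ with $\epsilon(1+\|\Pi\|_\infty)<\eta/2$. Apply Lemmas 1(a) and 2 to the dual of $\Psi(e^{-\epsilon}z)$. By (1), we obtain a polynomial $Q$ with $|Q|\le e^{n\Psi}$ and
$$\sum_wa_wQ_we^{-\epsilon w}\ge\rho\,e^{n\Psi(e^{-\epsilon})-o(n)}.\tag{10}$$
We show that the left side is at most $\rho e^{-\delta\epsilon n+o(n)}$, which contradicts (9).

**The term $w=0$** is at most $e^{-(c+\epsilon)n}$.

**The terms $w>(1-\delta)n$.** For $r\ge1$, compute $Q_w$ by Cauchy's formula on the boundary of $\{|z|\le r\}\cup\mathcal D$. On the part where $|z|=r$, use (8). On the rest, (7) gives
$$\Psi(z)-\tfrac wn\log|z|\le\big(1-\delta-\tfrac wn\big)\log r\le\Phi(r)-\tfrac wn\log r .$$
For these $w$, the supremum defining $I(w/n)$ may be restricted to $r\ge1$. Hence $|Q_w|=O\big(e^{(1-2\delta)\epsilon n-nI(w/n)}\big)$. By (6), these terms contribute at most $\rho e^{-\delta\epsilon n+o(n)}$.

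**The terms $w\in W$.** Put
$$v_w=\frac1{2\pi i}\int_JQ(z)z^{-w-1}dz .$$
Since $\Psi\le0$ on $\mathbb T\setminus J$, we have $|Q_w-v_w|\le1$.

If $w\le q_2n$, deform $J$ to the part of $\partial\mathcal D$ inside the unit disc. If $w\ge(1-q_2)n$, deform it to the part outside. In both cases (7) gives $v_w=O(1)$. For the remaining $w$, we have $(1-\Xi(w))|v_w|\le e^{(\epsilon\|\Pi\|_\infty-\eta)n}\le1$. Thus
$$Q_w=\Xi(w)v_w+O(1).$$
By (6), the $O(1)$ terms contribute at most $\rho e^{-\delta\epsilon n+o(n)}$. What remains is
$$\frac{n+1}{2\pi i}\int_JQ(z)\int_{q_1}^{1-q_1}\sum_{w\in W}a_wB_q(w)\,(e^{-\epsilon}/z)^w\,dq\,\frac{dz}z .$$
By Proposition 8, its modulus is at most $(n+1)\rho e^{(\epsilon\|\Pi\|_\infty-\eta)n}\le\rho e^{-\epsilon n}$. This proves Theorem A. ∎

## 6. Sphere packings

This section is independent of Sections 2–5 and has its own notation.

Suppose Theorem B fails. Along a subsequence there are then periodic sets $\mathcal C\subset\mathbb R^n$ with minimum distance at least $\sqrt n/\pi$ and with $\rho\ge e^{-o(n)}$ points per unit volume. Let $L(F)$ be the average over $x\in\mathcal C$ of $\sum_{y\in\mathcal C}F(x-y)$. For Schwartz $F$, Poisson summation gives
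$$L(F)=\sum_zb_z\hat F(z),\qquad b_z\ge0,\quad b_0=\rho.\tag{11}$$
Use the radial variable $a=\pi|x|^2/n$, with volume element $V(a)\,da$, where $V(a)=n^{n/2}a^{n/2-1}/\Gamma(n/2)$. For radial $F$, write
$$L(F)=F(0)+\int FV\,dA,$$
where $A$ is a nonnegative measure on $[1/\pi,\infty)$.

### 6.1 Test functions

The *transform* of a radial $F$ is
$$P(s)=\int F(x)e^{-\pi s|x|^2}dx=\int_0^\infty FVe^{-nsa}\,da .$$
The transform of $\hat F$ is $s^{-n/2}P(1/s)$, and $F(0)=\lim_{s\to\infty}s^{n/2}P(s)$.

If $(1+s)^{n/2}P(s)$ is holomorphic near the closed right half-plane, including $\infty$, then $P$ is the transform of a radial Schwartz function. Indeed, its expansion in powers of $\frac{s-1}{s+1}$ is an expansion of $F$ in Laguerre functions with geometrically decaying coefficients.

Let $m$ be a nonnegative measure of bounded density on $[1,\infty)$, equal to $du/2u$ for large $u$. For $\operatorname{Re}s\ge0$ and a real constant $\chi(0)$, put
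$$\chi(s)=\chi(0)-\frac2\pi\int\arctan(s/u)\,dm(u),\qquad\phi(s)=\chi(1/s)-\tfrac12\log s.\tag{12}$$
Then $\operatorname{Re}\chi(it)=\chi(0)-m(\{u\le|t|\})$. The function $\chi$ is uniformly continuous, and $\chi(s)+\frac12\log s$ is holomorphic at $\infty$.

**Lemma 9.** For fixed $\lambda>0$ and large $n$, the function $e^{n\chi(s+\lambda)}/s$ is the Laplace transform of a nonnegative function.

*Proof.* Given $a>0$, let $\sigma$ minimize $\chi(\sigma)+a\sigma$ on $[\lambda,\infty)$. The inverse transform at $na$ is a positive multiple of
$$\int_{\mathbb R}\frac{e^{nh(t)}}{d+it}\,dt,\qquad d=1-\frac\lambda\sigma,\quad h(t)=\chi(\sigma+i\sigma t)-\chi(\sigma)+ia\sigma t .$$
When $d=0$, the integral means the limit $d\downarrow0$. For $t\ge0$, uniformly in $\sigma\ge\lambda$,
$$-\frac d{dt}\operatorname{Re}h(t)=\frac4\pi\int\frac{u\sigma^3t\,dm(u)}{|u^2+\sigma^2(1+it)^2|^2}\ge\frac{2\kappa t}{1+t^2}$$
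for some $\kappa>0$. To see this, keep only $u/\sigma\in[t+K,t+K+1]$, with $K$ large and fixed. So $\operatorname{Re}h(t)\le-\kappa\log(1+t^2)$.

Also, $s\chi'(s)$ is bounded in every sector $|\arg s|\le\theta<\pi/2$. Hence, uniformly for $|t|\le1$,
$$h(t)=i\beta t-vt^2+O(|t|^3),\qquad v\asymp1,\quad\beta\ge0,\quad\beta d=0 .$$
Replacing $h$ by $i\beta t-vt^2$ therefore changes the integral by $O\big(n^{-1/2}/(1+d\sqrt n)\big)$. The new integral is $2\pi\,\mathbb E[e^{-dZ}1_{Z>0}]$, where $Z$ is normal with mean $n\beta$ and variance $2nv$. This is at least a positive constant times $1/(1+d\sqrt n)$. ∎

For $\ell,\lambda>0$, let $F_0$ and $F$ be the Schwartz functions with transforms
$$P_0(s)=s^{-n/2}e^{n\chi(1/s+2\lambda)}\frac s{1+\lambda s},\qquad P(s)=P_0(s+2\ell)\,\frac{s+\ell/2}{s+\ell}.$$
The transform of $\hat F_0$ is $e^{n\chi(s+2\lambda)}/(s+\lambda)$, so $\hat F_0\ge0$ by Lemma 9. The shift by $2\ell$ multiplies $F_0$ by a Gaussian. On the Fourier side, the last factor becomes $\frac12+\frac1{2(1+\ell s)}$, the Laplace transform of a positive measure. Therefore $\hat F\ge0$, and
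$$L(F)\ge\rho P(0),\qquad F(0)\le e^{n\chi(0)}/\lambda.\tag{13}$$
Moving the inversion contour across the pole at $-\ell$ gives
$$FV=-\frac{n\ell}2P_0(\ell)e^{-n\ell a}+\frac n{2\pi}e^{-2n\ell a}\int_{\mathbb R}P(it-2\ell)e^{inat}\,dt.\tag{14}$$
Up to its rational factor, $P_0$ equals $e^{n\tilde\phi}$, where $\xi:=\sup|\tilde\phi-\phi|\to0$ as $\lambda\to0$.

First take $\chi(0)=0$ and $dm=du/2u$. Then $\chi=\phi=\phi_0$, where
$$\operatorname{Re}\phi_0(it)=-\tfrac12\log^+|t|,\qquad\phi_0'(s)=-\frac{\arctan s}{\pi s}.$$
In particular $\phi_0(\ell)>-\ell/\pi$. So for small $\lambda$, the first term of (14) dominates the second exponentially on $a\ge1/\pi$. By (13), both $\rho$ and $\int e^{-n\ell a}dA$ are $O(e^{\ell n})$. Since $\ell$ can be arbitrarily small and $A$ lives on $a\ge1/\pi$,
$$\rho=e^{o(n)},\qquad\int e^{-n\ell a}\,dA\le e^{-n\ell/\pi+o(n)}\quad\text{for every }\ell>0.\tag{15}$$

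Let $\gamma_t(x)=t^{-n/2}e^{-\pi|x|^2/t}$. For small fixed $\ell$, the gamma density $\gamma_tV$ is at most $e^{O(\ell)n-n\ell a}$. So, uniformly for $t$ in compact subsets of $(0,\infty)$,
$$0\le k\le\gamma_t\quad\Longrightarrow\quad L(k)\le k(0)+e^{o(n)}.\tag{16}$$

### 6.2 Non-resonance

Put $\Theta(s)=L(e^{-\pi s|x|^2})$.

**Proposition 10.** For every compact interval $J\subset(0,1)$ there is $\eta>0$ such that, for large $n$,
$$|\Theta(y+i\omega)|\le e^{-\eta n}y^{-n/2}\qquad(0<y\le\tfrac14,\ |\omega|\in J).$$

The model case is a lattice on which $\omega\,x\cdot x'$ is always an integer. Such a lattice has at most $\omega^{n/2}$ points per unit volume, whereas our packing has $e^{o(n)}$.

*Proof.* By conjugation we may assume $\omega>0$. For $s=y+i\omega$, (11) gives $|\Theta(s)|\le(|s|/y)^{n/2}\Theta(|s|^2/y)$. Since $\Theta(1)\le e^{o(n)}$, this settles all sufficiently small $y$.

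Suppose the claim fails. Along a subsequence we then have $|\Theta(\frac1{2v}+i\omega)|\ge(2v)^{n/2}e^{-o(n)}$. Here $\omega\in J$ and $v\ge2$ may depend on $n$, and $v$ is bounded.

Fix $1/e<t_0<t_1<t_2<\frac12$ with $et_2\max J<1$. Put $N=vt_0/(v-t_0)$ and $\alpha=v/(v+N)$. Note that $N\le v-t_0$.

For sequences of probability measures, write $\mu\lhd\nu$ if every $\nu$-negligible sequence of sets is $\mu$-negligible. This relation is transitive. It is preserved by dilation and, by Markov's inequality, by convolution with a probability measure.

Let $B_t=\{x:2\pi|x|^2\le tn\}$. Its volume is at most $(et)^{n/2}$.

*Step 1: localization.* Put
$$f_t(u)=\sum_{x\in\mathcal C}\gamma_t(x-u),\qquad\mu_u=f_v(u)^{-1}\sum_{x\in\mathcal C}\gamma_v(x-u)\,\delta_{x-u},$$
$$\varepsilon(u)=\Big|\iint e^{-i\pi\omega|x-x'|^2}d\mu_u\,d\mu_u\Big| .$$
Let $\mathbb E$ denote the average over a period. By (16), $\mathbb Ef_v^2\le e^{o(n)}$. By our assumption, $\mathbb E[f_v^2\varepsilon]\ge e^{-o(n)}$. Completing the square gives
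$$\mu_u*\gamma_N(z)=\gamma_{v+N}(z)\,f_{t_0}(u+\alpha z)/f_v(u).$$

Split $\gamma_{t_0}=\gamma'+\gamma''$, where $\gamma''$ is the part on which $\gamma_{t_0}>1$. Split $f_{t_0}=f'+f''$ accordingly. Since $t_0>1/e$, the mass of $\gamma''$ is negligible. Define
$$r'(u)=\int\gamma_{v+N}(z)\frac{f'(u+\alpha z)^2}{f_v(u)^2}\,dz,\qquad r''(u)=\int\gamma_{v+N}(z)\frac{f''(u+\alpha z)}{f_v(u)}\,dz .$$
As $\gamma'*\gamma'(0)\le1$, (16) gives $\mathbb E[f_v^2r']=\rho L(\gamma'*\gamma')\le e^{o(n)}$. Also $f_vr''=f_{v-t_0}*\gamma''$, so $\mathbb E[(f_vr'')^2]$ is negligible.

By Markov's inequality there is $u$ with $\varepsilon(u)\ge e^{-o(n)}$, $r'(u)\le e^{o(n)}$ and $r''(u)$ negligible. Put $\mu=\mu_u$. For every set $Y$, Cauchy–Schwarz gives $\mu*\gamma_N(Y)\le\sqrt{r'\gamma_{v+N}(Y)}+r''$. Hence
$$\mu*\gamma_t\lhd\gamma_{t+v}\qquad(t\ge N).\tag{17}$$

*Step 2: amplification.* Let $k$ be a large fixed even integer. Let $\mu_k$ be the law of $S=X_1-X_2+\dots-X_k$, where the $X_i$ are independent with law $\mu$. Put $\nu=e^{-i\pi\omega|x|^2}\mu$. Jensen's inequality and expansion of the $k$-th power give
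$$\varepsilon(u)^k\le\int|\hat\nu(-\omega x)|^k\,d\mu(x)\le\int|\hat\mu(\omega x)|\,d\mu_k(x).$$
A second application of Jensen's inequality gives
$$\iint e^{2\pi i\omega x\cdot x'}d\mu_k\,d\mu_k\ge\varepsilon(u)^{k^2}=e^{-o(n)}.\tag{18}$$

*Step 3: $\mu_k$ is spread out.* Let $Z\sim\gamma_N$ be independent of the $X_i$. By (17), $X_1+Z\lhd\gamma_{v+N}$ and $S+Z\lhd\gamma_{kv+N}$. Gaussian concentration then shows that, outside a negligible event, $S\in B_{kv+1}$ and $X_1\in B_{v+\zeta}$, for any fixed $\zeta>0$.

Put $E=\alpha Z-(1-\alpha)X_1$. Since $\alpha^2N+(1-\alpha)^2v=t_0$, we likewise have $E\in B_{t_0+\zeta}$ outside a negligible event. Now
$$S+E=\alpha(X_1+Z)+(S-X_1),\qquad\alpha^2(v+N)=v-t_0\ge N .$$
Repeated use of (17) therefore gives $S+E\lhd\gamma_{kv-t_0}$.

Fix $\tau>0$ with $\sqrt{t_0}+2\sqrt\tau<\sqrt{t_1}$. Put $\Lambda=(t_2/kv)^{n/2}$, and call $x$ *heavy* if $\mu_k(x+B_\tau)>\Lambda$. A maximal disjoint family of such balls shows that the heavy points are covered by at most $1/\Lambda$ translates of $B_{4\tau}$.

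So if $S$ is heavy, then, outside a negligible event, $S+E$ lies in a fixed set of volume at most $(ekv\,t_1/t_2)^{n/2}$. For large $k$ this set is $\gamma_{kv-t_0}$-negligible, because balls maximize Gaussian measure among sets of given volume. Thus $S$ is heavy with negligible probability.

Put $K=kv+1$, and let $\mu'$ be the restriction of $\mu_k$ to the non-heavy points of $B_K$. Replacing $\mu_k$ by $\mu'$ changes the left side of (18) negligibly.

*Step 4: a large sieve.* We use a Gaussian form of the double large sieve [BI]. Put $D=1+(2K\omega)^{-2}$ and $t=1/(2KD\omega^2)$. Gaussian integration gives
$$e^{2\pi i\omega x\cdot x'}=D^{n/2}e^{\pi(|x|^2+|x'|^2)/2K}\iint e^{2\pi iD\omega z\cdot z'}\gamma_t(z-x)\gamma_t(z'-x')\,dz\,dz' .$$
By Plancherel's theorem,
$$\Big|\iint e^{2\pi i\omega x\cdot x'}d\mu'd\mu'\Big|\le\Big(\frac e\omega\Big)^{n/2}\|\mu'*\gamma_t\|_2^2\le(e\omega KD)^{n/2}\big(\Lambda+e^{-\tau K\omega^2n/2}\big).$$
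The last step splits $\iint\gamma_{2t}(x-x')\,d\mu'd\mu'$ according to whether $x-x'\in B_\tau$. Since $e\omega t_2$ is bounded below $1$, the right side is negligible for large fixed $k$. This contradicts (18). ∎

### 6.3 Proof of Theorem B

For $0<t<1$ we have $\operatorname{Re}\phi_0(it)=0$ and $\phi_0'(it)=-\operatorname{artanh}(t)/\pi t$. The latter tends to $-\infty$ as $t\to1$. So we can choose a compact interval $J\subset(0,1)$ and $h>0$ such that $\operatorname{Re}\phi_0(s)\le-4\operatorname{Re}s$ on the two rectangles
$$0\le\operatorname{Re}s\le h,\qquad|\operatorname{Im}s|\in J .$$

Choose a smooth even function $g$ with the following properties:

* $g=0$ near $0$, and $g=-1$ for $|t|\ge1$;
* $g\le0$ off $\pm J$, and $g<0$ at the endpoints of $J$;
* $\int g(t)t^{-2}dt>0$, which a large bump inside $J$ ensures.

Let $\Pi$ be the bounded holomorphic function on the right half-plane, real on the positive axis, with $\operatorname{Re}\Pi(it)=g(t)$. By the Poisson formula, $\Pi(s)>0$ for small $s>0$.

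For small $\epsilon>0$, the function $-\frac12\log^+t+\epsilon g(1/t)$ is nonincreasing in $t>0$. So $\chi(s)=\phi_0(s)+\epsilon\Pi(1/s)$ has the form (12), with $\chi(0)=-\epsilon$ and $\phi=\phi_0+\epsilon\Pi$. For small $\epsilon$ we also have
$$\phi(2\epsilon)>-2\epsilon/\pi.\tag{19}$$
Finally, for small $\epsilon$, we have $\operatorname{Re}\phi(s)\le-3\operatorname{Re}s$ on the three sides of each rectangle that are off the imaginary axis. Near the endpoints of $\pm iJ$ this uses $g<0$.

Take $F$ as in §6.1 with $\ell=\epsilon$. Define
$$\Xi(a)=\frac{n-2}{2n}\,V(a)\int_0^{1/5}y^{n/2-2}e^{-nya}\,dy .$$
This is the probability that a gamma variable of shape $n/2-1$ is at most $na/5$. After decreasing the $\eta$ of Proposition 10, we have $1-\Xi(a)\le e^{-\eta n}$ for $a\ge3$, and $\eta<\frac1{20}$. Fix $\epsilon$ so small that also $\epsilon(1+\|\Pi\|_\infty)<\eta/2$.

Let $w(a)$ be the part of the integral in (14) over $\pm J$. The rest of that integral is $O(e^{\xi n})$. For $a\le3$, deforming onto the other sides of the rectangles gives $w(a)=O(e^{\xi n})$. For $a\ge3$, the bound on $1-\Xi$ gives $(1-\Xi(a))w(a)=O(e^{\xi n})$. Dropping the negative first term of (14), we obtain
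$$FV\le\frac n{2\pi}e^{-2n\epsilon a}\big(\Xi(a)w(a)+O(e^{\xi n})\big).$$

For $|t|\in J$, Proposition 10 gives
$$\int\Xi(a)e^{-n(2\epsilon-it)a}\,dA=\frac{n-2}{2n}\int_0^{1/5}y^{n/2-2}\big(\Theta(y+2\epsilon-it)-1\big)\,dy=O(e^{-\eta n}).$$
So the term $\Xi w$ contributes $O\big(ne^{(\xi+\epsilon\|\Pi\|_\infty-\eta)n}\big)$ to $L(F)$. Using (15) for the other term, and $F(0)\le e^{-\epsilon n}/\lambda$, we conclude that
$$L(F)\le e^{(\xi-2\epsilon/\pi)n+o(n)} .$$
But (13) gives $L(F)\ge e^{(\phi(2\epsilon)-\xi)n-o(n)}$. If $\lambda$, and hence $\xi$, is small enough, these two bounds contradict (19). This proves Theorem B. ∎
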